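# Strong multiplicity one for Euler products of degree two

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Ramakrishnan shows in [R] that two cuspidal representations of GL(2) coincide once their Hecke eigenvalues agree outside a set of primes of density less than $1/8$. Here we obtain the same conclusion, with the same sharp constant, when one of the two objects is a holomorphic newform and the other is only an Euler product with a functional equation of degree two. Nothing is assumed about its twists. Its gamma factor is arbitrary, and its conductor may be any positive real number.

Results of this kind are predicted by Selberg's orthogonality conjecture [S2], but without automorphy only very thin exceptional sets have been allowed. Murty and Murty [MM] and Kaczorowski and Perelli [KP] treat finite sets. Soundararajan [So] allows $O(x^{1/2-\varepsilon})$ exceptional primes up to $x$, and Farmer, Pitale, Ryan and Schmidt [FPRS] allow the coefficients at $p$ to differ by about $p^{-1/2}$ on average. For integral conductors one could hope to apply a converse theorem without twists, as proposed in [CF] and [BBB]. That approach has so far given modularity for small levels and finiteness in general, see [BLZ].

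We prove the upper bound half of the orthogonality conjecture between a newform and an Euler product of degree two. The method is to correlate the two series on the critical line and apply both functional equations. The main difficulty is to estimate the off-diagonal terms when the conductor is irrational. For this we use the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang [LMW].

## 2. Definitions and Statement of Main Results

Let $\mathcal S_2$ be the set of Dirichlet series $G(s)=\sum b(n)n^{-s}$ with the following properties.

**E.** For some integer $A\geq 2$ we have $G(s)=\prod_p\prod_{i=1}^A(1-\beta_i(p)p^{-s})^{-1}$ with $|\beta_i(p)|\le 1$.

**C.** For some $m\ge0$ the function $(s-1)^mG(s)$ is entire of finite order.

**F.** The function $\Lambda(s)=Q^s\prod_j\Gamma(\lambda_js+\mu_j)G(s)$ satisfies $\Lambda(s)=\epsilon\,\overline{\Lambda(1-\bar s)}$, where $Q,\lambda_j>0$, $\operatorname{Re}\mu_j\ge0$, $|\epsilon|=1$ and $\sum\lambda_j=1$.

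These are the degree two members of the Selberg class with polynomial Euler product. The conductor of $G$ is $q_G=4\pi^2Q^2\prod\lambda_j^{2\lambda_j}$. Condition **E** gives $|b(n)|\le\tau_A(n)$, the $A$-fold divisor function. We write $\tau=\tau_2$ and $e(x)=e^{2\pi ix}$.

Fix a normalized cuspidal newform
$$f(z)=\sum_{n\ge1}a(n)n^{(k-1)/2}e(nz)$$
of weight $k\geq1$ for $\Gamma=\Gamma_1(N)$, and put $F(s)=\sum a(n)n^{-s}$. By the theorems of Deligne and Deligne–Serre, $F\in\mathcal S_2$ with $A=2$. Also $q_F=N$. We prove two results.

**Theorem 2.1.** *Let $G\in\mathcal S_2$ with $G\ne F$, and for $0<\delta\le1$ put*
$$\Sigma(\delta)=\operatorname{Re}\sum_p\frac{a(p)\overline{b(p)}}{p^{1+\delta}}.$$
*If $q_G$ is not a Liouville number, then $\Sigma(\delta)$ is bounded above. For every $q_G$ we have $\Sigma(\delta)\le O(\log\log(1/\delta))$ along some sequence $\delta\to0$.*

For comparison, the Rankin–Selberg method gives
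$$\sum_p|a(p)|^2p^{-1-\delta}=\log(1/\delta)+O(1).\tag{2.1}$$
The upper Dirichlet density of a set $E$ of primes is $\limsup_{\delta\to0}\sum_{p\in E}p^{-1-\delta}/\log(1/\delta)$.

**Theorem 2.2.** *Let $G\in\mathcal S_2$ have $|b(p)|\le2$ for all $p$, as is the case when $A=2$. If $b(p)=a(p)$ outside a set of primes of upper Dirichlet density less than $1/8$, then $G=F$.*

The constant is best possible, by an example of Serre. Take $f$ of weight one with Galois image dihedral of order 8. Then $a(p)\neq0$ on a set of density $1/4$. A twist of $f$ by a quadratic character independent of this Galois representation differs from $f$ on a set of density $1/8$.

The full orthogonality conjecture also predicts a lower bound for $\Sigma(\delta)$. We do not prove that.

A *test function* is an element of $C_c^\infty(0,\infty)$. Implied constants may depend on $f$, on $G$ and on the parameter $r$ introduced below. They are uniform as test functions and Schwartz functions range over bounded sets. The letter $C$ denotes a constant depending only on $A$, not always the same one.

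## 3. A correlation integral and its functional equation

For a test function $V$ and $t>0$ set
$$G(t;V)=\sum_n\frac{b(n)}{n^{1/2+it}}V\Big(\frac nt\Big).$$
Separating $n$ and $t$ by Mellin inversion and using the mean value theorem for Dirichlet polynomials, we have
$$\int_T^{2T}|G(t;V)|^2\,dt\ll T^{1+\varepsilon}.\tag{3.1}$$
Put $c_G=q_G/4\pi^2$ and $\theta_G=\sum\operatorname{Im}\mu_j$.

**Lemma 3.1.** *There is a constant $\omega_G$ of modulus 1 such that, for $t\geq1$,*
$$G(t;V)=\chi_G(t)\overline{G(t;V^*)}+O(t^{-2/5}),$$
*where $\chi_G(t)=\omega_G(c_Gt^2/e^2)^{-it}t^{-2i\theta_G}$ and $V^*(x)=\overline{V(c_G/x)}$.*

**Proof:** With $\tilde V$ the Mellin transform,
$$G(t;V)=\frac1{2\pi i}\int_{(1)}G(\tfrac12+it+w)\tilde V(w)t^w\,dw.$$
By the Phragmén–Lindelöf principle $G$ has polynomial growth in strips, so we may move the line to $\operatorname{Re}w=-3/5$. The possible pole and the range $|w|>t^{1/4}$ contribute negligibly, since $\tilde V$ decays rapidly. In the remaining range, **F** and Stirling's formula give
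$$G(\tfrac12+it+w)=\chi_G(t)(c_Gt^2)^{-w}\Big(1+O\Big(\frac{|w|^2}{t}\Big)\Big)\sum_n\overline{b(n)}n^{-1/2+it+w},$$
with an absolutely convergent series. The error term contributes $O(t^{-2/5})$. Mellin inversion turns the main term into $\chi_G(t)\sum\overline{b(n)}n^{-1/2+it}V(c_Gt/n)$. $\square$

For $r>0$, $\operatorname{Re}z>0$ and test functions $V,U$ define
$$I(r,z;V,U)=\int_0^\infty F(t;V)\overline{G(t;U)}\,r^{it}\,t^{-1-z}\,dt.$$
This converges absolutely by (3.1). Put $\rho=q_F/q_G$, $\theta=2(\theta_F-\theta_G)$ and $\omega=\omega_F\overline{\omega_G}$, so that $\chi_F\overline{\chi_G}=\omega\rho^{-it}t^{-i\theta}$. Apply Lemma 3.1 to both factors and bound the errors by (3.1). Uniformly for $0<\delta\le 1$, we obtain
$$I(r,\delta;V,U)=\omega\,\overline{I(\rho/r,\delta-i\theta;V^*,U^*)}+O(1).\tag{3.2}$$
Here $V^*$ is formed with $c_F$ and $U^*$ with $c_G$. From now on $z$ is either $\delta$ or $\delta-i\theta$.

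**Lemma 3.2.** *Uniformly for $0<\delta\le1$,*
$$I(r,z;V,U)=\sum_n\frac{\overline{b(n)}}{n^{1+z}}\sum_ma(m)\kappa(m-rn)+O(1),$$
*where*
$$\kappa(u)=r^{-1/2}\int_0^\infty e^{-iux/r}V(r/x)\overline{U(1/x)}x^{-1-z}\,dx.$$

**Proof:** Let
$$\Theta(\xi,\lambda)=\lambda^{-1/2}\int_0^\infty e^{-i\xi x}V(\lambda/x)\overline{U(1/x)}x^{-1-z}\,dx.$$
This is smooth, compactly supported in $\lambda>0$ and Schwartz in $\xi$, and $\kappa(u)=\Theta(u/r,r)$. Opening both sums and putting $t=nx$ gives
$$I(r,z;V,U)=\sum_n\frac{\overline{b(n)}}{n^{1+z}}\sum_ma(m)\,\Theta\Big(n\log\frac m{rn},\frac mn\Big).$$
The interchange is valid for $\operatorname{Re}z$ large, and the identity persists for $\operatorname{Re}z>0$ by continuation.

Write $u=m-rn$. The terms with $|u|>n^{1/5}$ contribute $O(1)$, both here and in the statement. For the others, $n\log(m/rn)=u/r+O(n^{-3/5})$ and $m/n=r+O(n^{-4/5})$. So replacing $\Theta$ by $\kappa(u)$ costs $O(\sum n^{-7/5+\varepsilon})=O(1)$. $\square$

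## 4. The diagonal and the Euler factors

We want to show that only the terms $m=rn$ matter in Lemma 3.2. This takes three propositions, which are proved in Sections 6 and 7. The first is where the automorphy of $f$ is essential.

**Proposition A.** *There are $c>0$ and a Schwartz seminorm $\|\cdot\|$ with the following property. Let $W$ be a test function and $\kappa$ a Schwartz function with $\kappa(0)=0$. Let $X\geq1$, let $\beta\in\mathbb R$, and let $\alpha\in[\frac12,2]$ be rational with denominator at most $X^{1/2}$. Then*
$$\sum_{m,m'}a(m)\overline{a(m')}\,W\Big(\frac mX\Big)\overline{W\Big(\frac{m'}X\Big)}e(\beta m)\,\kappa(m'-\alpha m)\ll\|\kappa\|X^{1-c},$$
*with an implied constant depending only on $f$ and $W$.*

For $r>0$ and a Schwartz function $\kappa$, put
$$K(n)=\sum_ma(m)\kappa(m-rn).$$
Let $X$ be large and $L=\log X$. Hölder's inequality gives
$$\sum_{n\le4X}|K(n)|^4\ll XL^{15}.\tag{4.1}$$
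Let $h/q$ be the last convergent to $r$ with $q\le X^{1/2}$, so that $|qr-h|\le X^{-1/2}$. We call $X$ *admissible* if

- $r$ is rational and $\kappa(0)=0$, or
- $r$ is irrational and $q\ge L^B$.

Here $B$ is a sufficiently large constant depending only on $A$.

**Proposition B.** *There is $\varepsilon>0$, depending only on $A$, such that the following holds. Let $\mathcal P$ be the set of primes in $(P_0,P_1]$, where $P_0=\exp(L^\varepsilon)$ and $P_1=\exp(L^{1-\varepsilon})$. For admissible $X$,*
$$\sum_{\substack{X\le n\le4X\\ p\nmid n\ (p\in\mathcal P)}}\tau_A(n)|K(n)|\ll XL^{-21/20}.$$

**Proposition C.** *For admissible $X$ and a test function $W$ supported in $[1,4]$,*
$$\sum_n\overline{b(n)}K(n)W(n/X)\ll XL^{-21/20}.$$

The diagonal is described by the series
$$D(r,z)=\sum_{m=rn}\frac{a(m)\overline{b(n)}}{\sqrt{mn}}\,n^{-z},$$
which is $0$ for irrational $r$.

**Proposition 4.1.** *If $r$ is not a Liouville number then, uniformly for $0<\delta\le1$,*
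$$I(r,z;V,U)=D(r,z)\int_0^\infty V(rx)\overline{U(x)}x^z\frac{dx}x+O(1).$$
*If $r$ is a Liouville number, the same holds with error $O(\log^C(1/\delta))$ along a sequence $\delta\to0$.*

**Proof:** The main term is exactly the contribution of $m=rn$ in Lemma 3.2. If $r$ is rational, then $m-rn$ lies in a discrete group. Removing these terms therefore amounts to subtracting a narrow bump from $\kappa$ so as to make $\kappa(0)=0$.

Apply a smooth partition of unity with $X=2^j$ to what remains. By Proposition C the admissible $X$ contribute $O(\sum j^{-21/20})=O(1)$. By (4.1) any other $X$ contributes $O(X^{-\delta}L^C)$.

If $r$ is rational, every large $X$ is admissible. The same is true if $r$ is irrational and not a Liouville number, since then $q$ exceeds a fixed power of $X$.

Otherwise let $q'$ run over the denominators of the convergents to $r$, and take $\delta=q'^{-1/(2B)}$. All $X$ with $q'^2\le X\le\exp(\delta^{-2})$ are admissible. The smaller $X$ contribute $O(\log^Cq')$, and the larger ones contribute $O(1)$. $\square$

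Next we factor $D$. For rational $r$ we have $D(r,\delta)=\prod_pD_p(\operatorname{ord}_pr,\delta)$, where
$$D_p(j,\delta)=\sum_{l-i=j}a(p^l)\overline{b(p^i)}p^{-(l+i)/2-i\delta}.$$
In particular $D_p(0,\delta)=1+a(p)\overline{b(p)}p^{-1-\delta}+O(p^{-2})$. Choose $p_0$ so that $|D_p(0,\delta)|\ge1/2$ for all $p>p_0$ and $\delta\ge0$. Put $M(\delta)=\prod_{p>p_0}D_p(0,\delta)$. Then
$$\log|M(\delta)|=\Sigma(\delta)+O(1).\tag{4.2}$$
For each rational $r>0$,
$$\lim_{\delta\to0}\frac{D(r,\delta)}{M(\delta)}=c(r):=\prod_{p\le p_0}D_p(\operatorname{ord}_pr,0)\prod_{p>p_0}\frac{D_p(\operatorname{ord}_pr,0)}{D_p(0,0)},\tag{4.3}$$
where almost all factors equal 1.

Put $F_p(\zeta)=\sum_la(p^l)p^{-l/2}\zeta^l$ and define $G_p$ likewise. By **E**, both are holomorphic and zero-free on $|\zeta|\le1$. On the unit circle,
$$\sum_{j\in\mathbb Z}D_p(j,0)\zeta^j=F_p(\zeta)\overline{G_p(\zeta)}.\tag{4.4}$$
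So no $D_p(\cdot,0)$ vanishes identically, and we may fix a rational $r_0$ with $c(r_0)\neq0$.

**Proof of Theorem 2.1:** By (4.2) it is enough to bound $M(\delta)$. Let $r$ be rational and let $H$ be a test function. Choose $V,U$ with $V(rx)\overline{U(x)}=H(x)$. Insert Proposition 4.1 into both sides of (3.2), and substitute $x\mapsto c_G/x$ in the integral on the right. This gives
$$D(r,\delta)\int_0^\infty H(x)x^\delta\frac{dx}x=\omega\,\overline{D(\rho/r,\delta-i\theta)}\int_0^\infty H(x)\Big(\frac{c_G}x\Big)^{\delta+i\theta}\frac{dx}x+O(1).\tag{4.5}$$
If $q_G$ is a Liouville number, the error is instead $O(\log^C(1/\delta))$ along a sequence. There are three cases.

*Case 1: $\rho$ is irrational.* The main term on the right vanishes. Take $r=r_0$ and $\int H\,dx/x=1$. Then (4.3) shows that $M(\delta)$ is bounded by the error term. This case includes all Liouville conductors.

*Case 2: $\rho$ is rational and $\theta\ne0$.* Take $r=r_0$ and $H(x)=x^\delta H_0(x)$, where $\int H_0\,dx/x=1$ and $\int H_0x^{-i\theta}dx/x=0$. Again the main term on the right vanishes, so $M(\delta)=O(1)$.

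*Case 3: $\rho$ is rational and $\theta=0$.* Suppose that $|M(\delta)|\to\infty$ along a sequence $\delta\to0$. Pass to a subsequence on which $\overline M/M$ converges. Take $\int H\,dx/x=1$ and divide (4.5) by $M(\delta)$. We find a constant $\omega'$ of modulus 1 with
$$c(r)=\omega'\,\overline{c(\rho/r)}\qquad\text{for all rational }r>0.$$
Fix a prime $p$, put $e_p=\operatorname{ord}_p\rho$, and let $r$ run over $r_0p^{\mathbb Z}$. By (4.3) there is a constant $\omega_p\ne0$ with $D_p(j,0)=\omega_p\overline{D_p(e_p-j,0)}$ for all $j$. By (4.4), the quotient $\psi=F_p/G_p$ then satisfies
$$\psi(\zeta)=\omega_p\zeta^{e_p}\overline{\psi(\zeta)}\qquad(|\zeta|=1).$$
As $\psi$ is holomorphic and zero-free on the closed disc, comparing winding numbers gives $e_p=0$. Hence $\operatorname{Im}\log\psi$ is constant on the circle, and so $\psi\equiv\psi(0)=1$. This holds for every $p$, contrary to $G\ne F$. So $M(\delta)=O(1)$. $\square$

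**Proof of Theorem 2.2:** Let the exceptional set have upper density $\eta<1/8$. At an exceptional prime, $\operatorname{Re}a(p)\overline{b(p)}\ge-4\ge|a(p)|^2-8$. By (2.1),
$$\Sigma(\delta)\ge(1-8\eta+o(1))\log(1/\delta).$$
Theorem 2.1 now forces $G=F$. $\square$

## 5. Horocycles

This section collects the results needed for Proposition A. Let $\mathbf G=SL_2(\mathbb R)$ and
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad d(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},$$
so that $d(y)u(s)=u(ys)d(y)$.

Lift $f$ to the function $\phi(g)=(f|_kg)(i)$ on $\Gamma\backslash\mathbf G$. Given a test function $W$, choose the Schwartz function $\psi$ with $\int\psi(s)e(\xi s)\,ds=W(\xi)\xi^{(1-k)/2}e^{2\pi\xi}$. Then $\phi_W(g)=\int\phi(gu(s))\psi(s)\,ds$ satisfies
$$\phi_W(u(x)d(y))=y^{1/2}\sum_ma(m)W(my)e(mx).\tag{5.1}$$
It is a smooth vector in a cuspidal representation. So it has mean zero, and it decays rapidly at the cusps together with all its derivatives.

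Selberg's bound $\lambda_1\ge3/16$ from [S1] implies
$$\int_{\Gamma(M)\backslash\mathbf G}\Psi_1(xg)\overline{\Psi_2(x)}\,dx\ll\|g\|^{-2/5}\|\Psi_1\|_{\rm Sob}\|\Psi_2\|_{\rm Sob}\tag{5.2}$$
whenever one of the two functions has mean zero. Here $\|\cdot\|_{\rm Sob}$ is an $L^2$ Sobolev norm of fixed order, and the constant is independent of the level $M$.

**Lemma 5.1.** *There are absolute constants $c_1>0$ and $j_1\geq1$ with the following property. Let $\Psi$ be a smooth function on $\Gamma(M)\backslash\mathbf G$ whose Lie derivatives of order at most $j_1$ are bounded by $Z$. Let $w\in C_c^\infty(0,1)$ have $\int w=0$. Then, for $x_0\in[0,1]$ and $0<y\le1$,*
$$\int w(x)\Psi(u(x_0+x)d(y))\,dx\ll\|w\|_{C^{j_1}}ZM^{3/2}y^{c_1}.$$

**Proof:** We use the thickening argument of [KM]. Conjugation $b\mapsto d(y)^{-1}bd(y)$ does not expand lower triangular matrices $b$. So we may replace the integrand by a smooth average of $\Psi(u(x_0+x)b\,d(y))$ over such $b$ within $\eta$ of the identity, at a cost $O(\eta Z\|w\|_\infty)$.

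The result is an integral as in (5.2) with $g=d(y)$. Its second function has mean zero and Sobolev norm $O(\eta^{-O(1)}\|w\|_{C^{j_1}})$. Also $\|\Psi\|_{\rm Sob}\ll ZM^{3/2}$. Take $\eta$ to be a small power of $y$. $\square$

Let $\mathbf G$ act diagonally on the right of $\mathcal X=(\Gamma\backslash\mathbf G)^2$, and let $\mu$ be the invariant probability measure on $\mathcal X$. The next result is Theorem 1.1 of [LMW] for the arithmetic lattice $\Gamma\times\Gamma$, written for right actions.

**Theorem 5.2.** *There are constants $A_1,c_2>0$ and a Sobolev norm $\mathcal N$ with the following property. Let $z_0$ lie in a fixed compact subset of $\mathcal X$, let $R$ be sufficiently large, and let $T\ge R^{A_1}$. Then at least one of the following holds.*

*(i) For all $\Psi\in C_c^\infty(\mathcal X)$,*
$$\Big|\int_0^1\Psi(z_0u(x)d(1/T))\,dx-\int\Psi\,d\mu\Big|\le\mathcal N(\Psi)R^{-c_2}.$$

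*(ii) Within distance $R^{A_1}(\log T)^{A_1}/T$ of $z_0$ there is a point whose $\mathbf G$-orbit is closed and has volume at most $R$.*

The norm $\mathcal N$ involves finitely many derivatives and at most polynomial weights at the cusps. So (i) extends by approximation to smooth functions that decay rapidly with their derivatives.

## 6. Proof of Proposition A

We may assume that $X$ is large. Put $y=1/X$ and write $\kappa(v)=\int w(x)e(-vx)\,dx$. Since $\kappa(0)=0$, the function $w$ is the derivative of a Schwartz function. Apply a smooth partition of unity to this antiderivative. This expresses $w$ as a sum of translates of functions in $C_c^\infty(0,1)$, each of integral zero, whose $C^{j_1}$ norms sum to $O(\|\kappa\|)$.

Let $\phi_1=\phi_{W(\cdot/\alpha)}$ and $\phi_2=\phi_W$. By (5.1), the sum in the proposition equals
$$X\alpha^{-1/2}\int w(x)\,\phi_1(u(\alpha x+\beta)d(\alpha y))\,\overline{\phi_2(u(x)d(y))}\,dx.$$
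Put $\Phi=\phi_1\otimes\overline{\phi_2}$. As $u(1)\in\Gamma$, it is enough to prove
$$J:=\int w(x)\Phi(z_0u(x)d(y))\,dx\ll X^{-c}\tag{6.1}$$
when $w\in C_c^\infty(0,1)$, $\int w=0$, $\|w\|_{C^{j_1}}\le1$ and
$$z_0=(\Gamma g_1,\Gamma g_2),\qquad g_1=u(x_1)d(\alpha),\qquad g_2=u(x_2),\qquad x_1,x_2\in[0,1].$$
Apply Theorem 5.2 with $T=X$ and $R=X^{c_3}$, where $c_3>0$ is small.

Suppose first that (i) holds. We remove the weight $w$ by the device of Venkatesh [V]. For $\ell\geq1$ let $\Phi_\ell(z)=\ell^{-1}\int_0^\ell\Phi(zu(s))\,ds$. Since $u(x)d(y)u(s)=u(x+ys)d(y)$, replacing $\Phi$ by $\Phi_\ell$ changes $J$ by $O(\ell y)$.

By (5.2), applied in each factor, $\int|\Phi_\ell|^2d\mu\ll\ell^{-4/5}$. Also $\mathcal N(|\Phi_\ell|^2)\ll\ell^{O(1)}$. Cauchy's inequality and (i) therefore give
$$|J|^2\ll\ell^{-4/5}+\ell^{O(1)}R^{-c_2}+\ell^2y^2.$$
Taking $\ell$ to be a small power of $R$ proves (6.1).

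Now suppose that (ii) holds, and put $Z=R^{A_1}(\log X)^{A_1}$. The nearby point is $(\Gamma g_1',\Gamma g_2')$ with $g_i'=g_i+O(Zy)$. Put $g_0=g_1'g_2'^{-1}$. Then $\Gamma\cap g_0^{-1}\Gamma g_0$ is a lattice of covolume $O(R)$.

It follows that $g_0=\gamma/\sqrt{\det\gamma}$ for a primitive integer matrix $\gamma$. The index of $SL_2(\mathbb Z)\cap\gamma^{-1}SL_2(\mathbb Z)\gamma$ in $SL_2(\mathbb Z)$ is at least $\det\gamma$, so $\det\gamma\ll R$. Moreover
$$g_0=g_1g_2^{-1}+O(Zy),\qquad g_1g_2^{-1}=u(x_1-\alpha x_2)d(\alpha).$$
The lower left entry of $\gamma$ is an integer of size $O(R^{1/2}Zy)$, so it vanishes. Thus $g_0=u(\beta_0)d(\alpha_0)$, where $\alpha_0$ is rational with denominator $O(R^{1/2})$ and $|\alpha-\alpha_0|\ll Zy$. Because $\alpha$ has denominator at most $X^{1/2}$, we must have $\alpha_0=\alpha$.

Hence $g_1g_2^{-1}=g_0u(\sigma y)$ for some $\sigma\ll Z$, and
$$\Phi(z_0u(x)d(y))=\Psi(u(x_2+x)d(y)),\qquad\Psi(g)=\phi_1(g_0gu(\sigma))\overline{\phi_2(g)}.$$
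The function $\Psi$ is invariant under $\Gamma(N\det\gamma)$, and its derivatives of order at most $j_1$ are $O(Z^{2j_1})$. Lemma 5.1 gives $J\ll Z^{2j_1}R^{3/2}X^{-c_1}$. This proves (6.1) if $c_3$ is small enough. $\square$

## 7. Proof of Propositions B and C

We need the estimate
$$\sum_{p\le x}\frac{|a(p)|}p\le\frac{17}{18}\log\log x+O(1),\tag{7.1}$$
which goes back to [EMS]. To see it, note that
$$t\le1+\tfrac12(t^2-1)-\tfrac1{18}(t^2-1)^2\qquad(0\le t\le2).$$
Rankin–Selberg theory for $f$ and for its adjoint lift [GJ] gives
$$\sum_{p\le x}\frac{|a(p)|^2-1}p=O(1),\qquad\sum_{p\le x}\frac{(|a(p)|^2-1)^2}p\ge\log\log x-O(1),$$
and (7.1) follows.

**Proof of Proposition B:** This is a sieve bound in the manner of Holowinsky [H], carried out along a strip of real slope. Let $H=L^\varepsilon$, and let $\mathcal R$ be the set of pairs of integers $(m,n)$ with $X\le n\le4X$ and $0<|m-rn|\le H$. Pairs with $|m-rn|>H$ are negligible by the decay of $\kappa$. Pairs with $m=rn$ contribute nothing, by admissibility. So we must bound the sum of $\tau_A(n)|a(m)|$ over those $(m,n)\in\mathcal R$ for which $n$ has no prime factor in $\mathcal P$.

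*Step 1: removing sparse sets.* Since $\sum_{\mathcal R}\tau_A(n)^2\tau(m)^2\ll XL^C$, we may discard any subset of size $O(XL^{-B})$. Put $\Delta=qm-hn$, so that $\Delta\ll X$. When $\Delta\neq0$, call $p\in\mathcal P$ *special* if $p\mid hq\Delta$. There are $O(L)$ special primes.

Let $J=\lfloor X^{1/2}\rfloor$. A *segment* is a set
$$\{(m_0+jh,\ n_0+jq):1\le j\le J\}$$
with $m_0,n_0$ integers, $0\le n_0\le4X$ and $|m_0-rn_0|\le H+1$. There are $O(XH)$ segments, each point of $\mathcal R$ lies on $J$ of them, and $\Delta$ is constant on each. We discard the following points.

1. Those with $\Delta=0$. There are none if $r$ is rational, and $O(X/q)=O(XL^{-B})$ otherwise.
2. Those with $p^2\mid m$ for some $p\in\mathcal P$. There are $O(XH/P_0)$.
3. Those where a special prime $p$ divides $m$. For each $p\mid h$ there are $O(XH/p)$ such points. For $p\nmid h$ they form a proportion $O(1/p)$ of any segment. In all there are $O(XHL/P_0)$.
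4. Those where more than $k_0=\lceil C_0\log L\rceil$ primes of $\mathcal P$ divide $mn$. There are at most $2^{-k_0}\sum_{\mathcal R}\tau(m)\tau(n)\ll XL^{-B}$, if $C_0$ is large.

Let $\mathcal R'$ be the set that remains.

*Step 2: Hölder's inequality.* Let $0<\nu\le1$. For $p\in\mathcal P$ define
$$\xi_p(m,n)=\begin{cases}0&\text{if }p\mid n,\\ |a(p)|^{1+\nu}&\text{if }p\mid m,\ p\nmid n,\\1&\text{otherwise.}\end{cases}$$
Write $m^\flat$ for the largest divisor of $m$ with no prime factor in $\mathcal P$. Our sum over $\mathcal R'$ is at most $T_1^{1/(1+\nu)}T_2^{\nu/(1+\nu)}$, where
$$T_1=\sum_{\mathcal R'}\prod_{p\in\mathcal P}\xi_p,\qquad T_2=\sum_{\mathcal R}\big(\tau_A(n^\flat)\tau(m^\flat)\big)^{1+1/\nu}.$$
The primes $p\ll X$ outside $\mathcal P$ have $\sum1/p=2\varepsilon\log L+O(1)$. A fixed positive power of $\tau_A(n^\flat)$ has the form $1*g$ with $g\geq0$ multiplicative and supported on products of these primes. Its mean up to $x$ is at most $\sum_{e\le x}g(e)/e$. With Cauchy's inequality this gives
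$$T_2\ll XL^{O_{\nu,A}(\varepsilon)}.\tag{7.2}$$

*Step 3: sieving a segment.* Fix a segment with $\Delta\ne0$, and let $\mathcal P'$ be its set of non-special primes. For $p\in\mathcal P'$, exactly one class of $j$ modulo $p$ has $p\mid m$, exactly one has $p\mid n$, and these classes differ. So the mean of $\xi_p$ over $j$ modulo $p$ is $1+(|a(p)|^{1+\nu}-2)/p$.

Put $\eta_p=\sqrt{\xi_p}-1$. Then $|\eta_p|\le1$, and $\eta_p=0$ unless $p\mid mn$. At the points of $\mathcal R'$ on the segment, items 3 and 4 give
$$\prod_{p\in\mathcal P}\xi_p\le\prod_{p\in\mathcal P'}\xi_p=\Xi:=\Big(\sum_{S\subset\mathcal P',\ |S|\le k_0}\ \prod_{p\in S}\eta_p\Big)^2.$$
The function $\Xi$ is nonnegative on the whole segment. Expanding the square, its average over $j\le J$ is $\mathbb E\,\Xi+O(P_1^{4k_0}/J)$. Here $\mathbb E$ is the mean for independent uniform residues modulo the primes of $\mathcal P'$, and the error is $O(X^{-1/4})$.

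Let $\Omega$ be the number of primes of $\mathcal P'$ dividing $mn$. We always have $\Xi\le4^\Omega$, and $\Xi=\prod_{\mathcal P'}\xi_p$ when $\Omega\le k_0$. Hence
$$\mathbb E\,\Xi\le\prod_{p\in\mathcal P'}\Big(1+\frac{|a(p)|^{1+\nu}-2}p\Big)+2^{-k_0}\,\mathbb E\,8^\Omega.$$
Since $\mathbb E\,8^\Omega\ll L^{14}$, the last term is negligible. Also $\sum_{\mathcal P'}1/p=(1-2\varepsilon)\log L+o(1)$. Using (7.1) and summing over the segments, we obtain
$$T_1\ll XL^{2^\nu\cdot17/18-2+5\varepsilon}.\tag{7.3}$$

By (7.2) and (7.3), our sum is $O(XL^E)$ with
$$E=\frac{2^\nu\cdot17/18-2}{1+\nu}+O_{\nu,A}(\varepsilon).$$
The first term tends to $-19/18<-21/20$ as $\nu\to0$. Choose $\nu$ small and then $\varepsilon$ small. $\square$

**Proof of Proposition C:** We use the bilinear method of [MV], [Ka] and [BSZ]. Proposition B handles those $n$ with no prime factor in $\mathcal P$.

Let $\omega_{\mathcal P}(l)$ be the number of primes of $\mathcal P$ dividing $l$. If $n$ has a prime factor in $\mathcal P$, and none to the second power, then Ramaré's identity reads
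$$b(n)=\sum_{pl=n,\ p\in\mathcal P}\frac{b(p)b(l)}{1+\omega_{\mathcal P}(l)}.$$
Only $O(X/P_0)$ integers $n\le4X$ are divisible by the square of a prime in $\mathcal P$. On these both sides are $O(\tau_A(n)\tau(n))$, so they are negligible by (4.1).

Split $\mathcal P$ into $O(L)$ ranges $P<p\le2P$ and put $Y=X/P$. By Cauchy's inequality in $l$, the contribution $\mathcal B$ of one range satisfies
$$|\mathcal B|^2\ll YL^C\sum_{p,p'}|S(p,p')|,\tag{7.4}$$
where
$$S(p,p')=\sum_lK(pl)W\Big(\frac{pl}X\Big)\overline{K(p'l)W\Big(\frac{p'l}X\Big)}.$$
By (4.1), the terms with $p=p'$ sum to $O(XL^C)$.

Let $p\ne p'$ and $\alpha=p'/p$. Open the two factors $K$ as sums over $m$ and $m'$. The decay of $\kappa$ lets us replace $W(pl/X)$ by $W(m/rX)$, and $W(p'l/X)$ by $W(m'/rX)$, with total error $O(X^{1/2})$. Thus
$$S(p,p')=\sum_{m,m'}a(m)\overline{a(m')}\,W\Big(\frac m{rX}\Big)\overline{W\Big(\frac{m'}{rX}\Big)}\sum_{l\in\mathbb Z}\kappa(m-rpl)\overline{\kappa(m'-rp'l)}+O(X^{1/2}).$$
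Put $v=m'-\alpha m$, which lies in $p^{-1}\mathbb Z$. By Poisson summation the inner sum is
$$\sum_{j\in\mathbb Z}e\Big(\frac{jm}{rp}\Big)\kappa_j(v),\qquad\kappa_j(v)=\frac1{rp}\int\kappa(u)\overline{\kappa(v+\alpha u)}\,e\Big(-\frac{ju}{rp}\Big)du.$$
Each Schwartz seminorm of $\kappa_j$ is $O(p^{-1}(1+|j|/p)^{-2})$.

*The terms with $v\ne0$.* Fix $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. These terms are isolated by replacing $\kappa_j(v)$ with $\kappa_j(v)-\kappa_j(0)\chi(pv)$. The new functions vanish at $0$, and their seminorms sum to $p^{O(1)}=X^{o(1)}$. Proposition A, with $\beta=j/rp$ and $rX$ in place of $X$, shows that these terms contribute $O(X^{1-c/2})$. We may assume $c<1$.

*The terms with $v=0$.* Here $m=ps$ and $m'=p's$ for an integer $s$, and the contribution is
$$\ll\sum_{s\ll Y}\tau(s)^2\sum_{l\in\mathbb Z}|\kappa(p(s-rl))|.\tag{7.5}$$
Terms with $s=rl$ vanish or do not occur, by admissibility. So the inner sum is $O(1/P)$ unless $0<|s-rl|\le P^{-1/2}$ for some $l$, in which case it is $O(1)$.

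For rational $r$ the second possibility does not arise. For irrational $r$, any $q$ consecutive multiples of $r$ are $(2q)^{-1}$-separated modulo 1. So the number of such $s$ is
$$\ll(Y/q+1)(qP^{-1/2}+1)\ll YL^{-B},$$
using $L^B\le q\le X^{1/2}\le Y$. By Cauchy's inequality, (7.5) is $O(YL^{C-B/2})$.

Inserting these estimates in (7.4) gives
$$|\mathcal B|^2\ll X^2L^C\big(P^{-1}+PX^{-c/2}+L^{-B/2}\big).$$
For $B$ large this is $O(X^2L^{-6})$. Summing over the $O(L)$ ranges completes the proof. $\square$

## 8. Further Questions

1. Is $\Sigma(\delta)$ also bounded below? This is a non-vanishing problem at $s=1$ for $\sum a(n)\overline{b(n)}n^{-s}$, and (4.5) gives no information when $M(\delta)\to0$.
2. Can the exception for Liouville conductors in Theorem 2.1 be removed? It has no effect on Theorem 2.2.
3. Do the theorems hold when $f$ is a Maass form? Our arguments use the Ramanujan bound, above all in Proposition B.
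4. Is there a density theorem for two members of $\mathcal S_2$ when neither is known to be automorphic? This would need a replacement for Proposition A.

## References

[BBB] S. Bettin, J. W. Bober, A. R. Booker, B. Conrey, M. Lee, G. Molteni, T. Oliver, D. J. Platt, R. S. Steiner, *A conjectural extension of Hecke's converse theorem*, arXiv:1704.02570.

[BLZ] A. R. Booker, M. Lee, N. Zubrilina, *Towards a twistless converse theorem*, arXiv:2611.07921.

[BSZ] J. Bourgain, P. Sarnak, T. Ziegler, *Disjointness of Moebius from horocycle flows*, in From Fourier Analysis and Number Theory to Radon Transforms and Geometry, Springer, 2013.

[CF] J. B. Conrey, D. W. Farmer, *An extension of Hecke's converse theorem*, Int. Math. Res. Not. (1995).

[EMS] P. D. T. A. Elliott, C. J. Moreno, F. Shahidi, *On the absolute value of Ramanujan's τ-function*, Math. Ann. 266 (1984).

[FPRS] D. W. Farmer, A. Pitale, N. C. Ryan, R. Schmidt, *Multiplicity one for L-functions and applications*, arXiv:1305.3972.

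[GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. École Norm. Sup. 11 (1978).

[H] R. Holowinsky, *A sieve method for shifted convolution sums*, Duke Math. J. 146 (2009).

[Ka] I. Kátai, *A remark on a theorem of H. Daboussi*, Acta Math. Hungar. 47 (1986).

[KM] D. Kleinbock, G. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. 171 (1996).

[KP] J. Kaczorowski, A. Perelli, *Strong multiplicity one for the Selberg class*, C. R. Acad. Sci. Paris 332 (2001).

[LMW] E. Lindenstrauss, A. Mohammadi, Z. Wang, *Effective equidistribution for some one parameter unipotent flows*, Ann. of Math. 202 (2025).

[MM] M. R. Murty, V. K. Murty, *Strong multiplicity one for Selberg's class*, C. R. Acad. Sci. Paris 319 (1994).

[MV] H. L. Montgomery, R. C. Vaughan, *Exponential sums with multiplicative coefficients*, Invent. Math. 43 (1977).

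[R] D. Ramakrishnan, *A refinement of the strong multiplicity one theorem for GL(2)*, Invent. Math. 116 (1994).

[S1] A. Selberg, *On the estimation of Fourier coefficients of modular forms*, Proc. Sympos. Pure Math. 8 (1965).

[S2] A. Selberg, *Old and new conjectures and results about a class of Dirichlet series*, Proceedings of the Amalfi Conference on Analytic Number Theory, 1992.

[So] K. Soundararajan, *Strong multiplicity one for the Selberg class*, Canad. Math. Bull. 47 (2004).

[V] A. Venkatesh, *Sparse equidistribution problems, period bounds and subconvexity*, Ann. of Math. 172 (2010).
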